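\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.08in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\title[Cascades for subconformal defocusing wave equations]
{Polynomial Cascades for Defocusing Wave Equations below the Conformal Power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct solutions with polynomially growing Sobolev norms for the
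defocusing wave equation $\partial_t^2u-\Delta u+|u|^{p-1}u=0$ on $\R^d$, for
every $d\geq2$ and every power $1<p<1+4/(d-1)$. There are an explicit
$\kappa_*>0$ and a dense set of data in $H^\infty\times H^\infty$ such that
$\|u(t)\|_{\dot H^s}/t^{\kappa(s-1)}\to\infty$ for all $s>1$ and
$\kappa<\kappa_*$. Generic data have the same growth along a sequence of times.
The result covers the cubic equation in the plane, where $\kappa_*=1/18$, and
powers for which all localized solutions scatter. The data may be arbitrarily
small, and in this form the result fails at the conformal power.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

The conserved energy of a defocusing equation bounds one derivative of the
solution for all time. Bourgain asked whether higher derivatives can
nevertheless be unbounded, and how fast they can grow
\cite{BourgainGrowth,BourgainProblems}. For the cubic Schr\"odinger equation on
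$\mathbb T^2$, growth by any prescribed factor was obtained by
Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT}, and Chen recently
constructed orbits whose norms tend to infinity \cite{ChenTorus}. Unbounded
orbits on $\R\times\mathbb T^2$ are due to Hani--Pausader--Tzvetkov--Visciglia
\cite{HPTV}. In these examples a compact direction keeps the interacting waves
together. On the real line, unbounded orbits are known for the cubic Szeg\H{o}
equation \cite{Pocovnicu} and for the cubic half-wave equation \cite{ChenLine},
whose linear parts do not disperse.

We consider a dispersive equation on the whole space, namely
\begin{equation}\label{eq:nlw}
 \partial_t^2u-\Delta u+|u|^{p-1}u=0,
 \qquad (u,\partial_tu)(0)=(u_0,u_1),
\end{equation}
where $u$ is real valued and $x\in\R^d$, $d\geq2$. Its long-time behavior
depends on the number
\[
 \sigma:=\frac{(d-1)(p-1)}2 ,
\]
because $|u|^{p-1}=O(t^{-\sigma})$ when $u$ is a localized free wave. The
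nonlinearity is short range if $\sigma>1$, and the equation is conformally
invariant if $\sigma=2$.

At the conformal power, Strichartz's inequality \cite{Strichartz} gives
scattering for small data in $\dot H^{1/2}\times\dot H^{-1/2}$
\cite{Strauss,LindbladSogge}. No spatial decay is needed, and the same argument
bounds the $\dot H^{3/2}$ norm uniformly in time. Below the conformal power,
decay and scattering have been studied mainly for data in weighted spaces; see
Pecher \cite{Pecher}, Glassey--Pecher \cite{GlasseyPecher}, and Hidano
\cite{Hidano}. Results of Yang \cite{Yang} and Wei--Yang \cite{WeiYangPlane}
imply, for example, that all smooth compactly supported data scatter in the
energy space when $d=3$, $(1+\sqrt{17})/2<p<3$, and when $d=2$,
$1+\sqrt8<p<5$. These works leave open whether the higher Sobolev norms of a
general smooth solution remain bounded. We show that they need not, for any
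subconformal power.

Unless stated otherwise, we assume from now on that
\begin{equation}\label{eq:range}
 1<p<1+\frac4{d-1},\qquad\text{that is,}\qquad 0<\sigma<2 .
\end{equation}
For data in $H^1\times L^2$, equation \eqref{eq:nlw} then has a unique global
solution in $C(\R;H^1)\cap C^1(\R;L^2)$, and the energy
\[
 \int_{\R^d}\Bigl(\frac12|\partial_tu|^2+\frac12|\nabla u|^2
 +\frac{|u|^{p+1}}{p+1}\Bigr)\dd x
\]
is conserved \cite{GinibreVelo}. Our phase space is the Fr\'echet space
\[
 \X:=H^\infty(\R^d)\times H^\infty(\R^d),
 \qquad H^\infty:=\bigcap_{m\geq0}H^m .
\]
We write $\Pi_\lambda$ for the Fourier projection onto $\{|\xi|\geq\lambda\}$,
$\norm\cdot_2$ for the norm of $L^2$, and $x=(x_1,x')\in\R\times\R^{d-1}$. The
notation $A\lesssim B$ means $A\leq CB$, and $A\asymp B$ means
$A\lesssim B\lesssim A$.

For data in $\X$, the norm $\norm{u(t)}_{\dot H^s}$ is bounded on bounded time
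intervals when $1\leq s\leq3/2$; see Lemma~\ref{lem:flow}. The same is true for
$s\leq2$ if $d\leq3$, and for every $s\geq1$ if $(d,p)=(2,3)$. For other values
of $s$ the nonlinearity may be too rough, and we allow the norm to be infinite.

\subsection{Results and ideas}

Put
\begin{equation}\label{eq:kappa-star}
 \kappa_*:=\frac{(p-1)(2-\sigma)}{2(p+1)^2+4\sigma}.
\end{equation}
This number is positive throughout the range \eqref{eq:range}.

\begin{theorem}[Dense polynomial cascades]\label{thm:limit}
Let $d\geq2$ and assume \eqref{eq:range}. There is a dense set of data in $\X$
whose solutions satisfy
\begin{equation}\label{eq:tail}
 \liminf_{t\to\infty}\;(\log t)\norm{\Pi_{t^\kappa}\nabla u(t)}_2>0
 \qquad\text{for all }0\leq\kappa<\kappa_* .
\end{equation}
Consequently,
\begin{equation}\label{eq:limit}
 \lim_{t\to\infty}\frac{\norm{u(t)}_{\dot H^s}}{t^{\kappa(s-1)}}=+\infty
 \qquad\text{for all }s>1\text{ and }0\leq\kappa<\kappa_* .
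\end{equation}
This set contains data $(g,-\partial_1g)$ with $g$ in any prescribed
neighborhood of zero in $H^\infty$.
\end{theorem}

For the cubic equation on $\R^2$ one has $\kappa_*=1/18$. In that case the
growth is also pointwise: the solutions we construct satisfy
$\norm{\partial_1^8u(t)}_{L^\infty}\to\infty$ (Remark~\ref{rem:pointwise}). In
three dimensions the theorem applies to all $1<p<3$.

\begin{theorem}[Generic polynomial cascades]\label{thm:generic}
Under the same assumptions, there is a dense $G_\delta$ subset of $\X$ whose
solutions satisfy
\begin{equation}\label{eq:limsup}
 \limsup_{t\to\infty}\frac{\norm{u(t)}_{\dot H^s}}{t^{\kappa(s-1)}}=+\infty
 \qquad\text{for all }s>1\text{ and }0\leq\kappa<\kappa_* .
\end{equation}
\end{theorem}

The endpoint of \eqref{eq:range} cannot be included in
Theorem~\ref{thm:limit}. At the conformal power, all data $(g,-\partial_1g)$
with $g$ small in $H^\infty$ have bounded orbits in $\dot H^{3/2}$
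(Remark~\ref{rem:conformal}). In dimensions two and three the $\dot H^2$ norm
grows at most polynomially (Remark~\ref{rem:upper}), so a power of $t$ is the
correct scale. We do not claim that $\kappa_*$ is optimal, and our data do not
decay rapidly in space.

The proof starts from a plane wave of small amplitude $\eps$ and unit thickness
which travels in one direction. The nonlinearity acts on it through the slow
time $T=\eps^{p-1}t$. Set $q=(p+1)/2$. A weighted energy inequality shows that,
for any $\alpha>q^{-2}$, most of the energy stays in a slab of thickness
$O(T^\alpha)$. The same inequality shows that the mean of
$|u/\eps|^{p+1}$ over this slab is $O(1/T)$. Per unit of transverse area, the
squared $L^2$ norm of $u/\eps$ in the slab is therefore $O(T^{\alpha-1/q})$.
Since $q^{-2}<q^{-1}$, we may take $\alpha<1/q$. The slab then keeps its energy
and loses its $L^2$ norm, which forces the frequency to increase.

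A plane wave has infinite energy. However, up to time $t$ a point of the slab
depends only on a part of the initial layer of width $O(\sqrt{tT^\alpha})$.
Cutting off the data at that width gives a packet of energy
\[
 \eps^2(tT^\alpha)^{(d-1)/2}
 =\bigl(t^{\sigma-2}\,T^{2+\alpha\sigma}\bigr)^{1/(p-1)} .
\]
When $\sigma<2$ this is small even if $T$ is a small positive power of $t$. The
initial frequency is of order one, so the packet is small in every Sobolev
norm. We use one such packet for each dyadic time interval.

Several ingredients come from earlier work. Lindblad and Tao proved an averaged
decay estimate for the one-dimensional defocusing equation \cite{LindbladTao}.
Wei and Yang obtained pointwise decay by means of multipliers which are products
of powers of the two null coordinates \cite{WeiYangLine}. The multiplier in
Lemma~\ref{lem:plane} is of their type. We use it with small exponents and
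uniformly in the amplitude, and we give the computation in full. Concentration
along a light ray is the obstruction to low-regularity well-posedness below the
conformal power found by Lindblad and Sogge \cite{LindbladSogge}; our packets
have the same geometry at large scales. To obtain a limit as $t\to\infty$, we
add distant packets whose time windows cover a half-line. This technique was
used by Chen for the half-wave equation \cite{ChenLine}, together with a
category argument in $H^\infty$. The passage from long-time instability to
generic unbounded orbits by Baire's theorem goes back to Hani \cite{Hani}.

\subsection{Organization of the paper}
Section~\ref{sec:tools} collects two facts about the flow and about frequency
localization. Section~\ref{sec:packets} treats plane waves and turns them into
packets of finite energy. Section~\ref{sec:cascades} assembles the packets and
proves both theorems.

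\section{Finite-time and localization tools}\label{sec:tools}

Let $r=2(d+1)/(d-1)$, so that $1/r'-1/r=2/(d+1)$ and $H^1\subset L^r$.
Strichartz's inequality \cite{Strichartz} states that, for any time interval
$I\ni0$,
\begin{equation}\label{eq:strichartz}
 \norm w_{L^r(I\times\R^d)}
 +\sup_{t\in I}\norm{(w,\partial_tw)(t)}_{\mathcal H}
 \lesssim\norm{(w,\partial_tw)(0)}_{\mathcal H}
 +\norm{(\partial_t^2-\Delta)w}_{L^{r'}(I\times\R^d)},
\end{equation}
where $\mathcal H=\dot H^{1/2}\times\dot H^{-1/2}$. If $|I|\leq1$, one may
instead take $\mathcal H=H^{1/2}\times H^{-1/2}$ and measure the forcing in
$L^{r'}+L^1_tL^2_x$. The following consequences are standard.

\begin{lemma}[Continuity and domain of dependence]\label{lem:flow}
\leavevmode
\begin{enumerate}
\item[(i)] On bounded subsets of $H^1\times L^2$ and bounded time intervals,
the flow of \eqref{eq:nlw} is Lipschitz for the norm of
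$H^{1/2}\times H^{-1/2}$. For data in $\X$, the norm $\norm{u(t)}_{H^{3/2}}$ is
locally bounded in time.
\item[(ii)] Let $u,\tilde u\in C(\R;H^1_{\rm loc})\cap C^1(\R;L^2_{\rm loc})$
solve \eqref{eq:nlw}, and let their data agree on an open set $\mathcal O$. For
$t\geq0$, one has $u(t)=\tilde u(t)$ almost everywhere on
$\{x:\overline B(x,t)\subset\mathcal O\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The difference $w$ of two solutions satisfies $(\partial_t^2-\Delta)w=-Ww$. By
\eqref{eq:range},
\[
 |W|\lesssim1+|u|^{4/(d-1)}+|\tilde u|^{4/(d-1)} .
\]
In case (i), the last two terms are bounded in $L^\infty_tL_x^{(d+1)/2}$. On a
short interval, H\"older's inequality therefore allows us to absorb $Ww$ into
the left side of the local form of \eqref{eq:strichartz}. Iteration gives the
Lipschitz bound. Applying it to $u$ and its spatial translates bounds the
difference quotients of $u$ in $H^{1/2}$, which proves (i).

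Let $\Gamma$ be a closed backward light cone whose base lies in $\mathcal O$.
Inside $\Gamma$, the function $w$ agrees with the linear wave which has zero
data and forcing $-\mathbf 1_\Gamma Ww$. The same absorption, with the norms of
$w$ and $W$ restricted to $\Gamma$, gives $w=0$ in $\Gamma$. This proves (ii).
\end{proof}

\begin{lemma}[Local detection of high frequencies]\label{lem:detect}
Let $u\in H^1(\R^d)$, and suppose that $\Omega'$ contains the unit neighborhood
of $\Omega\subset\R^d$. For $\lambda>0$ and $N\geq1$,
\begin{equation}\label{eq:detect}
 \norm{\nabla u}_{L^2(\Omega)}
 \leq2\norm{\Pi_\lambda\nabla u}_2+\frac\lambda N\norm{\nabla u}_2
 +C_dN\norm u_{L^2(\Omega')} .
\end{equation}
\end{lemma}

\begin{proof}
Let $k$ be a smooth probability density supported in the unit ball, and put
$k_N=N^dk(N\,\cdot)$. The symbol of $h\mapsto h-k_N*h$ is bounded by
$\min\{2,|\xi|/N\}$. Hence $\norm{\nabla u-k_N*\nabla u}_2$ is at most the sum
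of the first two terms in \eqref{eq:detect}. On $\Omega$ we have
$k_N*\nabla u=(\nabla k_N)*(\mathbf 1_{\Omega'}u)$, and Young's inequality gives
the third term.
\end{proof}

\section{The packet construction}\label{sec:packets}

\subsection{Plane waves of small amplitude}

Recall that $q=(p+1)/2>1$. Fix a real function
$\varphi\in C_c^\infty((-1,1))$ with $\norm{\varphi'}_{L^2(\R)}=1$. For
$0<\mu\leq1$, let $v=v_\mu$ solve the one-dimensional problem
\begin{equation}\label{eq:plane}
 \partial_t^2v-\partial_x^2v+\mu|v|^{p-1}v=0,
 \qquad (v,\partial_tv)(0)=(\varphi,-\varphi').
\end{equation}
The nonlinearity is $C^1$ and defocusing, so $v$ is a global $C^2$ solution. It
vanishes for $|x|\geq|t|+1$. If $\mu=\eps^{p-1}$, then $\eps v_\mu(t,x_1)$
solves \eqref{eq:nlw}.

\begin{lemma}[Concentration near the front]\label{lem:plane}
Let $q^{-2}<\alpha<q^{-1}$. There are $K\geq1$ and $0<\mu_0\leq1/(3K)$ with the
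following property. If $\mu\leq\mu_0$, $\mu t\geq1$, and $Y=(\mu t)^\alpha$,
then
\begin{align}
 \norm{\partial_xv_\mu(t)}_{L^2(|x-t|\leq KY)}&\geq\tfrac12,
 \label{eq:plane-lower}\\
 \norm{v_\mu(t)}_{L^2(|x-t|\leq2KY)}&\lesssim(\mu t)^{-(1/q-\alpha)/2}.
 \label{eq:plane-upper}
\end{align}
All constants are independent of $\mu$ and $t$.
\end{lemma}

\begin{proof}
We use the null coordinates
\[
 \tau=1+\frac{t+x}2,\qquad y=1+\frac{t-x}2,\qquad
 \partial_\tau=\partial_t+\partial_x,\qquad\partial_y=\partial_t-\partial_x .
\]
For nonnegative times, $\tau,y\geq\frac12$ on the support of $v$. Put
\[
 e=v_y^2,\qquad f=v_\tau^2,\qquad V=\frac\mu q|v|^{p+1}.
\]
The equation reads $v_{\tau y}=-\mu|v|^{p-1}v$, and it gives
\begin{equation}\label{eq:laws}
 \partial_\tau e+\partial_yV=0,\qquad
 \partial_yf+\partial_\tau V=0,\qquad
 \partial_y(vv_\tau)=v_\tau v_y-qV .
\end{equation}

\emph{Conserved quantities.} By \eqref{eq:laws}, the integrals of $e+V$ and
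$f+V$ over $\R$ do not depend on time. Initially $e=4(\varphi')^2$ and $f=0$,
so
\begin{equation}\label{eq:momenta}
 \int_\R(e+V)\dd x\geq4,\qquad \int_\R(f+V)\dd x\lesssim\mu .
\end{equation}
The first identity in \eqref{eq:laws} also gives
\[
 \frac{\mathrm d}{\mathrm dt}\int_\R y(e+V)\dd x=\int_\R V\dd x\lesssim\mu .
\]
Since $y\geq t/2$ for $x\leq0$, the integral of $e$ over $\{x\leq0\}$ is
$O(\mu+1/t)$. Thus
\begin{equation}\label{eq:right-half}
 \int_{x\geq0}e(t,x)\dd x\geq4-C\mu\qquad\text{when }\mu t\geq1 .
\end{equation}

\emph{The multiplier.} As $q^2\alpha>1$, we can choose $a$ so small that, with
$b=\alpha a$,
\begin{equation}\label{eq:ab}
 0<a\leq1-\frac1q,\qquad a(1-b)\leq q^2b(1-a).
\end{equation}
Let $T=1+\mu\tau$. On a neighborhood of the support of $v$, define the positive
weights
\[
 A=(1-b)\,y^aT^{-b},\qquad
 B=\frac a\mu\,y^{a-1}T^{1-b},\qquad
 D=\frac{2a(1-b)}q\,y^{a-1}T^{-b}.
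\]
They satisfy $A_y+B_\tau=qD$. The derivatives $A_\tau$, $B_y$, $D_\tau$, and
$D_y$ are negative, while $D_{\tau y}$ is positive. By \eqref{eq:ab},
\begin{equation}\label{eq:discriminant}
 4A_\tau B_y=4ab(1-a)(1-b)\,y^{2a-2}T^{-2b}\geq D^2 .
\end{equation}
Set
\[
 P=Ae+BV-\tfrac12D_yv^2,\qquad Q=AV+Bf+Dvv_\tau,
\]
and extend both functions by zero outside the support of $v$. Using
\eqref{eq:laws}, we find
\begin{equation}\label{eq:divergence}
 \partial_\tau P+\partial_yQ
 =A_\tau v_y^2+Dv_\tau v_y+B_yv_\tau^2-\tfrac12D_{\tau y}v^2\leq0 .
\end{equation}
Here the terms containing $V$ cancel because $A_y+B_\tau=qD$, and the quadratic
form in $(v_y,v_\tau)$ is nonpositive by \eqref{eq:discriminant}.

\emph{The weighted estimate.} Fix $t$ with $\mu t\geq1$; in particular,
$t\geq1$. We integrate \eqref{eq:divergence} over the region
$\{(t',x):0\leq t'\leq t,\ x\geq t'-t\}$. Its lateral boundary is the segment
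$\ell$ from $(0,-t)$ to $(t,0)$, along which $y$ is constant. This gives
\begin{equation}\label{eq:integrated}
 \int_{x\geq0}(P+Q)(t,x)\dd x+2\int_\ell Q\dd\tau
 \leq\int_\R(P+Q)(0,x)\dd x\lesssim1 .
\end{equation}
The last bound is uniform in $\mu$. Indeed, $v_\tau=0$ initially, and the factor
$\mu$ in $V$ cancels the factor $\mu^{-1}$ in $B$.

The function $v$ vanishes near the initial point of $\ell$. An integration by
parts therefore gives
\[
 \int_\ell Dvv_\tau\dd\tau
 =\tfrac12(Dv^2)(t,0)-\tfrac12\int_\ell D_\tau v^2\dd\tau\geq0,
\]
so the integral of $Q$ over $\ell$ is nonnegative. For $x\geq0$ we have
$\mu y\leq\mu\tau\leq T$. Together with \eqref{eq:ab}, this yields
\[
 \frac{D^2}{2B|D_y|}=\frac{(1-b)\,\mu y}{q(1-a)\,T}\leq1,
 \qquad\text{and hence}\qquad
 Bv_\tau^2+Dvv_\tau+\tfrac12|D_y|v^2\geq0 .
\]
It follows that $P+Q\geq Ae+BV$ for $x\geq0$. On this part of the support of
$v(t)$ we also have $T\asymp\mu t$, and so $T^b\asymp Y^a$. Thus
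\eqref{eq:integrated} implies
\begin{equation}\label{eq:weighted}
 \int_{x\geq0}\Bigl[\Bigl(\frac yY\Bigr)^ae
 +\frac{\mu t}Y\Bigl(\frac yY\Bigr)^{a-1}|v|^{p+1}\Bigr](t,x)\dd x\lesssim1 .
\end{equation}

\emph{Conclusion.} Let $K\geq1$. At a point of the support with $|x-t|>KY$, we
have $y\geq KY/2$. By \eqref{eq:weighted}, such points contribute $O(K^{-a})$
to \eqref{eq:right-half}. Choosing first $K$ large and then $\mu_0$ small, we
obtain
\[
 \int_{|x-t|\leq KY}v_y^2\dd x\geq3 .
\]
Now $2\partial_xv=v_\tau-v_y$, and $\norm{v_\tau}_{L^2}\lesssim\mu^{1/2}$ by
\eqref{eq:momenta}. After decreasing $\mu_0$, this proves
\eqref{eq:plane-lower}.

We may assume that $\mu_0\leq1/(3K)$. Then
\begin{equation}\label{eq:thin}
 3KY\leq3K\mu t\leq t .
\end{equation}
On the interval $J=\{|x-t|\leq2KY\}$ we therefore have $x\geq0$ and
$y\leq2KY$. Since $a<1$, the second term in \eqref{eq:weighted} gives
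$\int_J|v|^{p+1}\dd x\lesssim Y/(\mu t)$. By H\"older's inequality,
\[
 \int_Jv^2\dd x\lesssim Y^{1-1/q}\Bigl(\frac Y{\mu t}\Bigr)^{1/q}
 =(\mu t)^{\alpha-1/q},
\]
which is \eqref{eq:plane-upper}.
\end{proof}

\subsection{Packets of finite energy}

We now cut off the plane wave in the transverse variables. The region of
interest will lie outside the range of influence of the cutoff, so no
approximation argument is needed.

\begin{proposition}[One packet for each time window]\label{prop:packet}
There are constants $c_0>0$ and $C_m$, $m\in\N$, with the following property.
For every $0<\kappa<\kappa_*$ there is $t_0(\kappa)$ such that, for each
$t_*\geq t_0(\kappa)$, one can find $g\in C_c^\infty(\R^d)$ satisfying
\textup{(i)} and \textup{(ii)} below.
\begin{enumerate}
\item[(i)] For all $m\in\N$, one has $\norm g_{H^m}\leq C_m/\log t_*$.
\item[(ii)] Let $u$ be the solution with data $(g,-\partial_1g)$. For every
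$t\in[t_*,2t_*]$ there are sets $\Omega_t\subset\Omega_t'$ such that
\begin{equation}\label{eq:packet}
 \norm{\partial_1u(t)}_{L^2(\Omega_t)}\geq\frac{c_0}{\log t_*},
 \qquad
 \norm{u(t)}_{L^2(\Omega_t')}\leq t^{-\kappa}.
\end{equation}
The set $\Omega_t'$ contains the unit neighborhood of $\Omega_t$ and lies
within distance $4t_*$ of $\operatorname{supp}g$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $q=(p+1)/2$, definition \eqref{eq:kappa-star} can be written as
\[
 \kappa_*=\frac12\Bigl(\frac1q-\frac1{q^2}\Bigr)
 \frac{2-\sigma}{2+\sigma q^{-2}} .
\]
We may therefore choose $\alpha\in(q^{-2},q^{-1})$ and $\theta\in(0,1)$ such
that
\begin{equation}\label{eq:alpha-theta}
 \theta<\frac{2-\sigma}{2+\alpha\sigma},
 \qquad
 \kappa<\frac\theta2\Bigl(\frac1q-\alpha\Bigr).
\end{equation}
Let $K$ and $\mu_0$ be given by Lemma~\ref{lem:plane}. Define the coupling
$\mu$, the amplitude $\eps$, and the width $R$ by
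\begin{equation}\label{eq:parameters}
 \mu=t_*^{\theta-1},\qquad \eps^{p-1}=\mu,\qquad
 \eps R^{(d-1)/2}=\frac1{\log t_*}.
\end{equation}
For large $t_*$ and $t\in[t_*,2t_*]$, we have $\mu\leq\mu_0$ and
$1\leq\mu t\asymp t_*^\theta$. With $Y=(\mu t)^\alpha$,
\[
 R^2=(\log t_*)^{-4/(d-1)}\,t_*^{2(1-\theta)/\sigma},
 \qquad tY\asymp t_*^{1+\alpha\theta}.
\]
The first inequality in \eqref{eq:alpha-theta} is equivalent to
$2(1-\theta)/\sigma>1+\alpha\theta$. Hence, for large $t_*$,
\begin{equation}\label{eq:width}
 R^2>6KtY\qquad\text{for all }t\in[t_*,2t_*].
\end{equation}
In particular, $R\geq1$.

Fix a real $\chi\in C_c^\infty(\R^{d-1})$ which equals one on $\{|x'|\leq3\}$,
and put
\[
 g(x)=\eps\,\varphi(x_1)\chi(x'/R).
\]
Then $\norm g_{H^m}\leq C_m\eps R^{(d-1)/2}$, where $C_m$ depends only on $m$,
$\varphi$, and $\chi$. This proves (i).

For (ii), let
\[
 \Omega_t=\{|x_1-t|\leq KY,\ |x'|\leq R\},\qquad
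 \Omega_t'=\{|x_1-t|\leq2KY,\ |x'|\leq2R\}.
\]
Since $KY\geq1$ and $R\geq1$, the set $\Omega_t'$ contains the unit
neighborhood of $\Omega_t$. By \eqref{eq:thin}, each of its points is within
distance $t+3KY\leq4t_*$ of $\operatorname{supp}g$.

The data of $u$ and of the plane wave $\eps v_\mu(t,x_1)$ agree on
\[
 \mathcal O=\{z:|z_1|>1\}\cup\{z:|z'|<3R\}.
\]
Suppose that $x\in\Omega_t'$, $|z-x|\leq t$, and $|z_1|\leq1$. Then
$x_1-z_1\geq t-3KY\geq0$, and \eqref{eq:width} gives
\[
 |z'-x'|^2\leq t^2-(t-3KY)^2\leq6KtY<R^2 .
\]
Thus $|z'|<3R$. This shows that $\overline B(x,t)\subset\mathcal O$, so
Lemma~\ref{lem:flow} yields
\[
 u(t,x)=\eps v_\mu(t,x_1)\qquad\text{on }\Omega_t' .
\]
Integrating in $x'$ and using Lemma~\ref{lem:plane} and \eqref{eq:parameters},
we obtain
\[
 \norm{\partial_1u(t)}_{L^2(\Omega_t)}\geq\frac{c_0}{\log t_*},
 \qquad
 \norm{u(t)}_{L^2(\Omega_t')}\lesssim t_*^{-\theta(1/q-\alpha)/2},
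\]
where $c_0$ depends only on $d$. The second inequality in
\eqref{eq:alpha-theta} now gives \eqref{eq:packet} for large $t_*$.
\end{proof}

\section{Infinite cascades}\label{sec:cascades}

\subsection{Assembling the packets and proof of Theorem~\ref{thm:limit}}

Choose a sequence $\kappa_j\in(0,\kappa_*)$ which tends to $\kappa_*$ so slowly
that $2^j\geq t_0(\kappa_j)$ for all large $j$, say for $j\geq j_0$. For these
$j$, let $g_j$ be the function given by Proposition~\ref{prop:packet} with
exponent $\kappa_j$ and $t_*=2^j$.

Let $F_0\in C_c^\infty\times C_c^\infty$ and $J\geq j_0$. Translate
$g_J,g_{J+1},\ldots$ one after another, keeping the same names, so that the
support of $g_j$ is at distance greater than $2^{j+3}$ from the supports of
$F_0,g_J,\ldots,g_{j-1}$. Then it is also at distance greater than $2^{j+3}$
from the support of each later packet. Put
\begin{equation}\label{eq:datum}
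 g=\sum_{j\geq J}g_j,\qquad F=F_0+(g,-\partial_1g).
\end{equation}
The supports are disjoint. Hence, for every $m\in\N$,
\[
 \norm g_{H^m}^2=\sum_{j\geq J}\norm{g_j}_{H^m}^2
 \lesssim C_m^2\sum_{j\geq J}j^{-2}.
\]
Thus $F\in\X$, and $F\to F_0$ in $\X$ as $J\to\infty$. Since
$C_c^\infty\times C_c^\infty$ is dense in $\X$, the data \eqref{eq:datum} form a
dense set. The choice $F_0=0$ gives the small data in the last assertion of the
theorem.

Let $u$ be the solution with datum $F$, and let $t\in[2^j,2^{j+1}]$ with
$j\geq J$. Consider the translated sets $\Omega_t$ and $\Omega_t'$ attached to
$g_j$. A closed ball of radius $t$ centered in $\Omega_t'$ lies within distance
$2^{j+2}+2^{j+1}<2^{j+3}$ of $\operatorname{supp}g_j$. It therefore meets
neither the support of $F_0$ nor that of another packet. By
Lemma~\ref{lem:flow}, $u(t)$ agrees on $\Omega_t'$ with the solution generated
by $(g_j,-\partial_1g_j)$. Consequently,
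\begin{equation}\label{eq:window}
 \norm{\partial_1u(t)}_{L^2(\Omega_t)}\geq\frac{c_0}{\log t},
 \qquad
 \norm{u(t)}_{L^2(\Omega_t')}\leq t^{-\kappa_j}.
\end{equation}

Fix $0\leq\kappa<\kappa'<\kappa_*$. We apply Lemma~\ref{lem:detect} with
$\lambda=t^\kappa$ and $N=t^{\kappa'}$. Together with \eqref{eq:window}, it
gives
\[
 \frac{c_0}{\log t}\leq2\norm{\Pi_{t^\kappa}\nabla u(t)}_2
 +t^{\kappa-\kappa'}\norm{\nabla u(t)}_2+C_d\,t^{\kappa'-\kappa_j}.
\]
The energy bounds $\norm{\nabla u(t)}_2$, and $\kappa_j\to\kappa_*$ as
$t\to\infty$. The last two terms are therefore $o(1/\log t)$. Every
$t\geq2^J$ belongs to one of the dyadic intervals, so \eqref{eq:tail} follows.

Finally, let $s>1$. Using \eqref{eq:tail} with $\kappa'$ in place of $\kappa$,
we have for large $t$
\[
 \norm{u(t)}_{\dot H^s}
 \geq t^{\kappa'(s-1)}\norm{\Pi_{t^{\kappa'}}\nabla u(t)}_2
 \gtrsim\frac{t^{\kappa'(s-1)}}{\log t}.
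\]
This implies \eqref{eq:limit} and completes the proof of
Theorem~\ref{thm:limit}. \qed

\begin{remark}[Pointwise growth]\label{rem:pointwise}
Let $d=2$ and $p=3$. Since $\kappa_j\to\kappa_*$, the parameters chosen in
\eqref{eq:alpha-theta} satisfy $\theta_j\to4/9$. By \eqref{eq:parameters} and
\eqref{eq:width}, the area of $\Omega_t'$ is
$O(R^3/t)\leq t^{2/3+o(1)}$. For an integer $m\geq2$, interpolation in $x_1$ on
an interval of length at least one gives
\[
 \norm{\partial_1u}_{L^2(\Omega_t')}\lesssim
 \norm u_{L^2(\Omega_t')}^{1-1/m}\norm{\partial_1^mu}_{L^2(\Omega_t')}^{1/m}
 +\norm u_{L^2(\Omega_t')} .
\]
In view of \eqref{eq:window}, it follows that
$\norm{\partial_1^mu(t)}_{L^2(\Omega_t')}\geq t^{(m-1)/18-o(1)}$. Hence
\[
 \norm{\partial_1^mu(t)}_{L^\infty}\geq t^{(m-7)/18-o(1)} .
\]
\end{remark}

\subsection{The category argument and proof of Theorem~\ref{thm:generic}}

Write $u_F$ for the solution with datum $F\in\X$. By Lemma~\ref{lem:flow}, the
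map $F\mapsto u_F(t)$ is continuous from $\X$ to $L^2$ for each fixed $t$.
Fatou's lemma then shows that $F\mapsto\norm{u_F(t)}_{\dot H^s}$ is lower
semicontinuous. Hence the sets
\[
 \mathcal U(s,\kappa,n)=\bigcup_{t>n}
 \bigl\{F\in\X:\norm{u_F(t)}_{\dot H^s}>n\,t^{\kappa(s-1)}\bigr\}
\]
are open. For $s>1$ and $0\leq\kappa<\kappa_*$ they are dense, by
Theorem~\ref{thm:limit}. Let $\mathcal G$ be their intersection over $n\in\N$
and over rational $s$ and $\kappa$ in these ranges. By Baire's theorem,
$\mathcal G$ is a dense $G_\delta$ subset of $\X$. Its elements satisfy
\eqref{eq:limsup} for rational parameters.

Let now $s>1$ and $\kappa<\kappa_*$ be real. Choose rational numbers
$s'\in(1,s)$ and $\kappa'\in(\kappa,\kappa_*)$. Interpolation with the
$\dot H^1$ norm, which the energy controls, gives
\[
 \norm{u_F(t)}_{\dot H^{s'}}^{1/(s'-1)}
 \leq C\norm{u_F(t)}_{\dot H^s}^{1/(s-1)}
\]
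with $C$ independent of $t$. Thus \eqref{eq:limsup} for $(s',\kappa')$ implies
\eqref{eq:limsup} for $(s,\kappa)$. \qed

\medskip

We end with the two complementary bounds mentioned in the introduction. Both
are standard.

\begin{remark}[The conformal power]\label{rem:conformal}
Suppose that $p=1+4/(d-1)$, so that $pr'=r$. If $g\in H^\infty$ is small in
$\dot H^{1/2}$, then $(g,-\partial_1g)$ is small in
$\dot H^{1/2}\times\dot H^{-1/2}$. Inequality \eqref{eq:strichartz} and a
continuity argument show that $u$ is small in $L^r(\R^{1+d})$. Therefore
$|u|^{p-1}$ is small in $L^{(d+1)/2}(\R^{1+d})$. Applying
\eqref{eq:strichartz} to the spatial difference quotients of $u$, we obtain
\[
 \sup_{t\in\R}\norm{u(t)}_{\dot H^{3/2}}\lesssim\norm g_{\dot H^{3/2}} .
\]
\end{remark}

\begin{remark}[Polynomial upper bounds]\label{rem:upper}
Assume \eqref{eq:range} and let the data belong to $\X$. Take
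$\vartheta=(p-1)/2<1$ if $d=3$, and take any sufficiently small $\vartheta>0$
if $d=2$. In both cases the energy controls the norm of $u$ in
$L^{d(p-1)/\vartheta}$. The H\"older and Gagliardo--Nirenberg inequalities give
\[
 \norm{|u|^{p-1}\nabla u}_2
 \lesssim\norm{\nabla u}_{L^{2d/(d-2\vartheta)}}
 \lesssim\norm u_{\dot H^2}^{\vartheta},
\]
with constants depending on the energy. The energy inequality for $\nabla u$
then yields $\norm{u(t)}_{\dot H^2}\lesssim(1+|t|)^{1/(1-\vartheta)}$.
\end{remark}

\end{document}
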